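\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks]{hyperref}
\newcommand{\A}{\mathbb{A}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\Man}{\mathcal{M}^{\mathrm{an}}}
\newcommand{\ST}{\overline{\mathrm{ST}}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\depth}{\operatorname{depth}}
\newcommand{\la}{\lambda}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
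\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\title[Curvature of spaces of integral models]{On the curvature of spaces of integral models and canonical polystable reduction}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14D23, 14G22, 20E42}
\keywords{Good moduli spaces, buildings, CAT(0) spaces, K-stability}

\begin{document}

\begin{abstract}
Alper and Halpern-Leistner predicted that, for a stack with a separated good moduli space, the integral models of a point over a valued field form a CAT(0) space, and perhaps a Hadamard space. We settle this in residue characteristic zero. The prediction holds for the models over a fixed algebraically closed field with value group $\R$, and we determine when that space is complete. For the Berkovich space of models, it holds exactly when the stabilizer of the polystable limit has semisimple rank at most one. As an application, we single out a canonical polystable model of every stable point.
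\end{abstract}

\maketitle

\section{Introduction}

A separated good moduli space determines the limit of a family only up to S-equivalence. In the stack, a point $x$ over a valued field $K$ usually has many extensions over the valuation ring $K^\circ$, which we call \emph{models}. For the stack $B\GL_n$, the models are the lattices in $K^n$, and they sit in a Bruhat--Tits building. The non-positive curvature of that building lies behind many uniqueness and descent statements.

Pieces of this structure have been found on general stacks. The filtrations of a point form the degeneration space of \cite{HL14}, which generalizes the spherical building. The S-completeness condition of \cite{AHLH23} says that two models over a DVR differ by an elementary modification. In their survey \cite{AHL26}, Alper and Halpern-Leistner go further. They predict that the fibers of the map
\begin{equation}\label{e:map}
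(\cX^\wedge)_\eta\longrightarrow(\cX_K)^{\rm an},
\end{equation}
from the generic fiber of the formal completion to the analytification, carry natural metrics. They expect these fibers to be CAT(0) spaces, and perhaps Hadamard spaces, when $\cX$ has a separated good moduli space.

In this paper we decide this question in residue characteristic zero. The fiber of \eqref{e:map} parametrizes models, and it can be regarded as a space in two natural ways. One may take its points with values in a fixed field, or one may take the underlying set of the Berkovich space, in which all valued extensions occur at once. The two readings have different answers.

For a global quotient in Geometric Invariant Theory, it is well understood that semistable models are cut out by a convexity condition on the building of the acting group. See \cite{Bur92}, and \cite{SW25,GO26} for recent work. There the metric comes with the presentation, whereas a metric on the fibers of \eqref{e:map} has to be intrinsic. We define one from a norm on graded points. We then use the local structure theorem of \cite{AHR20} and Kempf's optimal cocharacters \cite{Kem78} to compare it with the building of a group attached to $x$. The set of models turns out to contain a ball of this building, which makes our criteria sharp for each individual point.

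\subsection{Main results}
Let $K$ be an algebraically closed field with a non-trivial real valuation and residue characteristic zero. We call $K$ \emph{full} if its value group is $\R$. Let $\cX$ be an algebraic stack of finite presentation over $K^\circ$ with affine diagonal. We assume that $\cX$ has a good moduli space $X$ that is separated and of finite type over $K^\circ$, and that the special fiber of $\cX$ is equipped with a norm on graded points (Definition \ref{d:norm}).

Fix $x\in\cX(K)$ admitting a model, and write $\cM(x)$ for the set of its models. Their special fibers lie in a single fiber of $\cX\to X$, which has a unique closed point $w$. A model is \emph{polystable} if its special fiber is $w$. Set
\[
G:=\Aut(w)\quad\text{and}\quad H:=G^\circ.
\]
We measure distances using \emph{boxes}, which are multi-parameter elementary modifications (Definition \ref{d:box}). Each box has two ends and a length.

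\begin{thm}\label{t:main}
With the above notation, the following hold.
\begin{enumerate}
\item (Metric) Any two models $\xi,\eta$ of $x$ are the ends of a box, and all such boxes have the same length $d(\xi,\eta)$. The function $d$ is a metric, and it is preserved by extension of $K$.
\item (Curvature) The completion of $\cM(x)$ is a Hadamard space. If $K$ is full, then $\cM(x)$ is CAT(0). More precisely, it is isometric to a closed convex subset of the extended building of $H$, whose interior is dense and consists of the polystable models.
\item (Completeness) Assume $K$ is complete and $H\ne1$. Then $\cM(x)$ is a Hadamard space if and only if $K$ is full and either $H$ is a torus or $K$ is spherically complete.
\end{enumerate}
\end{thm}

Next, let $\Man(x)$ be the set of models of $x$ over all valued extensions of $K$, where two models are identified if they agree over a common extension. It carries a largest metric $\bar d$ for which all the maps $\cM(x_L)\to\Man(x)$ are $1$-Lipschitz.

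\begin{thm}\label{t:berk}
Assume $K$ is complete. Then $(\Man(x),\bar d)$ is complete, geodesic and contractible. It is CAT(0) if and only if $H$ has semisimple rank at most one. Otherwise, it is not uniquely geodesic.
\end{thm}

The convexity in Theorem \ref{t:main} can be used to select a model. We say $x$ is \emph{stable} if it is a closed point of $\cX_K$ with finite stabilizer. The \emph{depth} of a model is its distance to the set of non-polystable models. Several models may have maximal depth, so we break the tie with the Euclidean metric. A two-step selection of this kind is used for test configurations in \cite{BHLLX21}.

\begin{thm}\label{t:canonical}
The space $\cM(x)$ is bounded if and only if $x$ is stable. If $x$ is stable and $K$ is full and spherically complete, then the models of maximal depth form a non-empty closed convex set. Its circumcenter is a polystable model, which is fixed by every isometry of $\cM(x)$ that preserves polystability.
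\end{thm}

In particular, this model is invariant under all automorphisms of $x$, including the semilinear ones that preserve $\cX$ and the norm. We deduce a statement over DVRs in Corollary \ref{c:dvr}, and one for K-semistable Fano varieties in Corollary \ref{c:fano}. We do not treat positive residue characteristic.

\medskip

Here is an outline. Background is recalled in \S\ref{s:prelim}, and facts about reductive groups over valued fields are collected in \S\ref{s:groups}. Theorem \ref{t:main} is proved in \S\ref{s:metric} and \S\ref{s:complete}, and Theorem \ref{t:berk} in \S\ref{s:berk}. Theorem \ref{t:canonical} and the applications occupy \S\ref{s:canonical}.

\section{Preliminaries}\label{s:prelim}

\subsection{Conventions}
The letter $L$ always denotes an algebraically closed valued extension of $K$, possibly $K$ itself. We write $v$ for its valuation, $L^\circ$ for its valuation ring and $\tilde L$ for its residue field. The value group is divisible and $L^\circ$ is strictly henselian. Hence torsors under smooth affine groups over $L$ or $L^\circ$ are trivial. Every such field has an algebraically closed extension that is full and spherically complete.

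We fix a subfield $\kappa\subset K^\circ$ mapping isomorphically onto $\tilde K$. Reductive groups may be disconnected. A \emph{Hadamard space} is a complete CAT(0) space, and we refer to \cite{BH99,Bac14} for the basic properties of these spaces.

\subsection{Models and local structure}
A \emph{model} of $x$ over $L$ is a point $\xi\in\cX(L^\circ)$ with an isomorphism $\xi_L\simeq x_L$. The set of their isomorphism classes is $\cM(x_L)$. Since $X$ is separated, all models lie over the same morphism $y\colon\Spec K^\circ\to X$. They are therefore the models of $x$ in
\[
\cY:=\cX\times_{X,y}\Spec K^\circ,
\]
a stack of finite presentation with good moduli space $\Spec K^\circ$.

\begin{prop}\label{p:local}
There is an isomorphism $\cY\simeq[U/G]$, where $U=\Spec A$ is of finite presentation over $K^\circ$ and $w$ is a $G$-fixed point of the special fiber. For every $L$, the point $w$ lies in the closure of each $H$-orbit in $U_{\tilde L}$.
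\end{prop}

\begin{proof}
In characteristic zero, being a good moduli space with affine diagonal descends to a finite stage of a filtered colimit \cite[\S7]{AHR19}. So $\cY$ is pulled back from a finite type stack $\cY_0$ with affine diagonal and good moduli space $\Spec R$, where $R\subset K^\circ$ is a finitely generated $\kappa$-algebra.

The reduction map $R\to\kappa$ is a closed point of $\Spec R$, and $w$ is the closed point of $\cY_0$ above it. By \cite[Theorem 4.12]{AHR20}, over an \'etale neighborhood of this point, $\cY_0$ is the quotient of an affine scheme by the reductive group $G$, and $w$ is a fixed point. The map $\Spec K^\circ\to\Spec R$ lifts to this neighborhood because $K^\circ$ is henselian. Base change gives $U$.

Since $(A\otimes\tilde L)^G=\tilde L$, the only closed $G$-orbit in $U_{\tilde L}$ is $\{w\}$. A $G$-orbit is a finite union of translates of an $H$-orbit, so the last claim follows.
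\end{proof}

Fix a maximal torus $T\subset H$ over $\kappa$, with cocharacter lattice $N$. A function $f\in A$ has \emph{weight} $\chi$ if $f(\tau^{-1}z)=\chi(\tau)f(z)$ for $\tau\in T$. We also fix a finite-dimensional $G$-stable $\kappa$-subspace $W\subset A$ generating $A$ over $K^\circ$.

\subsection{Norms on graded points}
The following notion is from \cite{HL14}.

\begin{defn}\label{d:norm}
A \emph{graded point} of a stack is a geometric point $p$ with a homomorphism $\gamma\colon\G_m^n\to\Aut(p)$. A \emph{norm on graded points} assigns to each of them a rational quadratic form $b_\gamma$ on $\R^n$, such that
\begin{enumerate}
\item $b_{\gamma\circ\phi}=b_\gamma\circ\phi$ for each homomorphism $\phi\colon\G_m^m\to\G_m^n$;
\item $b_\gamma$ is unchanged by isomorphisms and field extensions, and is locally constant in families;
\item $b_\gamma(1)>0$ if $n=1$ and $\gamma$ is non-trivial.
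\end{enumerate}
\end{defn}

The graded point $T\subset\Aut(w)$ gives a positive definite form $b$ on $N_\R$. We write $\|\cdot\|$ for $\sqrt b$ and for the dual norm. A representation $V$ of $G$ defines a vector bundle on $[U/G]$, which we also call $V$.

\begin{lem}\label{l:trace}
There are a faithful representation $V$ of $G$ and an integer $c>0$ with the following property. If $\gamma$ is a graded point of $\cY_{\tilde L}$, and $\chi_j\in\Z^n$ are its weights on the fiber of $V$, then
\[
\sum_j\langle\chi_j,\nu\rangle^2=c\,b_\gamma(\nu)\qquad\text{for all }\nu\in\R^n.
\]
\end{lem}

\begin{proof}
For a representation $V$ of $H$, let $t_V$ be the sum of the squares of its $T$-weights. Choose a faithful representation $V_0$ of $G$ and $\epsilon\in\Q_{>0}$ such that $b':=b-\epsilon t_{V_0}$ is positive definite.

The form $b'$ is invariant under the Weyl group. So it is the sum of a positive definite rational form on the central part of $N_\Q$ and positive rational multiples of the forms $t_{\mathfrak h_i}$, where the $\mathfrak h_i$ are the simple ideals of $\operatorname{Lie}H$. The first summand is a positive rational combination of squares of characters of $H$. Hence $mb'=t_{V_1}$ for some $m>0$ and some representation $V_1$ of $H$.

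As a function on cocharacters, $b'$ is invariant under conjugation by $G$. The representation of $G$ induced from $V_1$ therefore has form $[G:H]\,mb'$. A suitable sum $V$ of copies of this representation and of $V_0$ satisfies $t_V=cb$. This proves the formula for graded points at $w$.

A general graded point is a point $z\in U(\tilde L)$ fixed by a homomorphism $\gamma\colon\G_m^n\to H$. Kempf's optimal parabolic for degenerating $z$ to $w$ contains the stabilizer of $z$ in $H$, and each of its maximal tori contains an optimal cocharacter \cite{Kem78}. So some cocharacter commuting with $\gamma$ degenerates $z$ to $w$. This joins $(z,\gamma)$ to $(w,\gamma)$ by a family over $\A^1$, along which both sides of the formula are constant.
\end{proof}

\subsection{Boxes}
For $a=(a_1,\dots,a_n)\in L^n$ with $0<v(a_i)<\infty$, set
\[
B_a:=L^\circ[s_1,t_1,\dots,s_n,t_n]/(s_it_i-a_i)
\quad\text{and}\quad
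\ST_a:=[\Spec B_a/\G_m^n].
\]
Here the $i$-th factor of $\G_m^n$ acts on $t_i$ and $s_i$ with weights $1$ and $-1$. We allow $n=0$. For $n=1$, this is the stack that defines S-completeness in \cite{AHLH23}. The generic fiber of $\ST_a$ is $\Spec L$, and the equations $t=1$ and $s=1$ define two sections $\Spec L^\circ\to\ST_a$.

\begin{defn}\label{d:box}
A \emph{box} for $x_L$ is an $L^\circ$-morphism $\varphi\colon\ST_a\to\cX_{L^\circ}$ with an isomorphism of its generic fiber with $x_L$. Its \emph{ends} are the models given by the two sections. The point $s=t=0$ of the special fiber gives a graded point $\gamma$, and the \emph{length} of $\varphi$ is
\[
b_\gamma\big(v(a_1),\dots,v(a_n)\big)^{1/2}.
\]
\end{defn}

Since $B_a$ is flat over $L^\circ$ and $X$ is separated, every box factors through $\cY$.

\section{Reductive groups over valued fields}\label{s:groups}
In this section we record what we need about the set
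\[
\cB_L:=H(L)/H(L^\circ)=G(L)/G(L^\circ),
\]
with base point $o$. When $L$ is full, this is the extended Bruhat--Tits building of $H$.

\subsection{The metric}
For $\tau\in T(L)$, define $v(\tau)\in N_\R$ by $\langle\chi,v(\tau)\rangle=v(\chi(\tau))$. We use the Cartan decomposition
\[
H(L)=H(L^\circ)T(L)H(L^\circ),
\]
which holds for any real valuation \cite{BT72} (see also \cite{Cor20}). If $g^{-1}g'\in H(L^\circ)\tau H(L^\circ)$, set
\[
d(go,g'o):=\|v(\tau)\|.
\]

Take $V$ and $c$ from Lemma \ref{l:trace}. The map $go\mapsto gV(L^\circ)$ embeds $\cB_L$ in the set of lattices in $V_L$, and
\begin{equation}\label{e:divisors}
c\,d(go,g'o)^2=\sum_je_j^2,
\end{equation}
where the $e_j$ are the valuations of the elementary divisors of $g^{-1}g'$ on $V$. Thus, up to the factor $\sqrt c$, $\cB_L$ is a subspace of the Euclidean building $\cN_L$ of diagonalizable norms on $V_L$, which is CAT(0) \cite{Par00}.

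In particular, $d$ is a well-defined metric, and it is preserved by field extension. For full $L$, each set $gT(L)o$ is a flat in $\cN_L$, and any two points of $\cB_L$ lie in such a flat. So $\cB_L$ is convex in $\cN_L$, and hence CAT(0).

The Cartan decomposition also shows that, in any representation of $H$ whose weights have norm at most $C$,
\begin{equation}\label{e:entries}
\text{the matrix entries of $g^{\pm1}$ have valuation at least }-C\,d(o,go).
\end{equation}
The analogous bound holds for representations of $\GL(V)$.

\begin{lem}\label{l:closed}
If $H'\subset\GL(V)$ is a reductive $\kappa$-subgroup, then $H'(L)o$ is closed in $\GL(V)(L)o$.
\end{lem}

\begin{proof}
Suppose $g_no\to ho$ with $g_n\in H'(L)$. The variety $Z:=\GL(V)/H'$ is affine, and its point $z:=h^{-1}H'$ equals $h^{-1}g_nH'$ for all $n$. By \eqref{e:entries}, $v(f(z))\ge0$ for every $f\in\kappa[Z]$. So $z\in Z(L^\circ)$, and it lifts to some $h'\in\GL(V)(L^\circ)$. Then $hh'\in H'(L)$ and $hh'o=ho$.
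\end{proof}

\subsection{Rays from the base point}
For $\la\in N$, let $P_\la\subset H$ be the parabolic subgroup of those $p$ for which $\lim_{t\to0}\la(t)^{-1}p\la(t)$ exists. Fix $a\in L^\times$ with $v(a)>0$. Writing elements in a weight basis of $V$, we see the following for $h\in H(L^\circ)$:
\begin{itemize}
\item[(i)] if $h\in P_\la(L^\circ)$, then $h$ fixes $\la(a)o$;
\item[(ii)] if $h$ fixes $\la(a)o$, then its reduction lies in $P_\la$;
\item[(iii)] if the reduction of $h$ is trivial, then $h$ fixes $\la(a)o$ once $v(a)$ is small.
\end{itemize}

\begin{lem}\label{l:chamber}
If $\la,\mu\in N$ lie in the same closed Weyl chamber and $h\in H(L^\circ)$, then
\[
d\big(\la(a)o,\,h\mu(a)o\big)\ge v(a)\|\la-\mu\|.
\]
\end{lem}

\begin{proof}
We may assume $L$ is full. The left side is a convex function of $v(a)$ that vanishes at $0$, so it suffices to treat small $v(a)$.

Let $B\subset P_\la\cap P_\mu$ be the Borel subgroup of the chamber. Lifting the Bruhat decomposition of the reduction of $h$, write $h=h_1p\dot\sigma p'$. Here $h_1$ has trivial reduction, $p,p'\in B(L^\circ)$, and $\dot\sigma$ represents an element $\sigma$ of the Weyl group. By (i) and (iii), the distance equals $v(a)\|\la-\sigma\mu\|$. This is at least $v(a)\|\la-\mu\|$, since $\la$ and $\mu$ lie in the same chamber.
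\end{proof}

\section{The metric on the space of models}\label{s:metric}
In this section we prove parts (1) and (2) of Theorem \ref{t:main}. Choose a model of $x$ and represent it by $u\in U(K^\circ)$. Since $G$-torsors over $L^\circ$ are trivial,
\begin{equation}\label{e:models}
\cM(x_L)=\{go\in\cB_L\mid g^{-1}u\in U(L^\circ)\}.
\end{equation}
The fiber of the vector bundle $V$ at the model $go$ is the lattice $gV(L^\circ)$. To move a given model $go$ to the base point, we replace $u$ by $g^{-1}u$.

\subsection{Boxes compute the distance}

\begin{prop}\label{p:boxes}
Any two models of $x_L$ are the ends of a box. The length of any box is the distance in $\cB_L$ between its ends.
\end{prop}

\begin{proof}
By the Cartan decomposition, we may assume the models are $o$ and $\tau o$ with $\tau\in T(L)$. Set $\nu:=v(\tau)$. Consider the cone of those $\nu'\in N_\R$ such that, for each weight $\chi$ of $W$, the number $\langle\chi,\nu'\rangle$ is zero or has the sign of $\langle\chi,\nu\rangle$. It is rational polyhedral and contains $\nu$.

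Hence $\nu=\sum_i\alpha_i\la_i$, where the $\la_i\in N$ are linearly independent elements of the cone and $\alpha_i>0$. The $\alpha_i$ lie in the value group, because it is divisible. Choose $a_i$ with $v(a_i)=\alpha_i$, and set $\la(t):=\prod_i\la_i(t_i)$. Then $\la(a)o=\tau o$.

Consider the equivariant map
\[
\Spec L[t^{\pm1}]\to U,\qquad t\mapsto\la(t)^{-1}u.
\]
It pulls back a function $f\in W$ of weight $\chi$ to $f(u)t^m$, where $m_i=\langle\chi,\la_i\rangle$. If all $m_i\ge0$, this lies in $B_a$. Otherwise all $m_i\le0$, and
\[
f(u)t^m=f(\la(a)^{-1}u)\,s^{-m}\in B_a.
\]
So the map extends to $\Spec B_a$. It defines a box with ends $o$ and $\tau o$.

Now let $\varphi$ be any box. Then $\varphi^*V$ is a finitely generated graded projective $B_a$-module. The homogeneous non-units of $B_a$ generate a proper ideal, with quotient $\tilde L$. By the graded Nakayama lemma, the module has a homogeneous basis $(f_j)$. The degrees $\chi_j\in\Z^n$ of the $f_j$ are, up to a common sign, the weights of the graded point $\gamma$ of $\varphi$.

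The lattices at the two ends have bases
\[
(t^{-\chi_j}f_j)\quad\text{and}\quad(s^{\chi_j}f_j)=(a^{\chi_j}t^{-\chi_j}f_j).
\]
By \eqref{e:divisors} and Lemma \ref{l:trace}, the distance $d$ between the ends satisfies
\[
cd^2=\sum_j\langle\chi_j,v(a)\rangle^2=c\,b_\gamma(v(a)).\qedhere
\]
\end{proof}

\subsection{Convexity and polystable models}

\begin{prop}\label{p:convex}
The subset $\cM(x_L)\subset\cB_L$ is closed and contains the midpoint of any two of its points. If $L$ is full, it is convex.
\end{prop}

\begin{proof}
If $f\in W$ has weight $\chi$ and $\tau\in T(L)$, then
\begin{equation}\label{e:affine}
v\big(f(\tau^{-1}u)\big)=v(f(u))+\langle\chi,v(\tau)\rangle.
\end{equation}
So $\cM(x_L)$ meets $T(L)o$ in a set defined by affine inequalities. Any two models can be moved into $T(L)o$, and the value group is divisible. This gives the claims on midpoints and convexity.

Suppose that models $g_no$ converge to $go$. We have $g^{-1}u=(g^{-1}g_n)(g_n^{-1}u)$. Applying \eqref{e:entries} to $W$, we get $v(f(g^{-1}u))\ge0$ for all $f\in W$. So $go$ is a model.
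\end{proof}

\begin{prop}\label{p:interior}
The polystable models are dense in $\cM(x_L)$, and they form its interior in $\cB_L$. If $o$ is a polystable model over $K$, then there is $\epsilon>0$ such that, for every $L$, the set $\cM(x_L)$ contains the ball of radius $\epsilon$ about $o$.
\end{prop}

\begin{proof}
Suppose $o$ is polystable. Write $W=W^H\oplus W'$, with $W'$ stable under $H$. Since $w$ is fixed by $H$, all elements of $W'$ vanish at $w$. Hence there is $\delta>0$ with $v(f(u))\ge\delta$ for all $f\in W'$. By \eqref{e:entries}, $g^{-1}u$ is integral whenever $d(o,go)$ is at most a constant $\epsilon>0$ that depends only on $\delta$ and $W$. This proves the last claim. The same argument over $L$ shows that polystable models are interior.

Now take any model over $L$ and move it to $o$. Let $\bar u$ be its special fiber. By Proposition \ref{p:local} and the Hilbert--Mumford theorem, there is a cocharacter $\la$ with $\lim_{t\to0}\la(t)^{-1}\bar u=w$. After replacing $u$ by an $H(L^\circ)$-translate, we may assume $\la\in N$.

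Then $v(f(u))>0$ for each $f\in W$ of weight $\chi$ with $\langle\chi,\la\rangle<0$. By \eqref{e:affine}, for small $v(a)>0$ the point $\la(a)o$ is a model, and its special fiber is the limit $w$. This proves density.

If $o$ is interior, then $\la(a)^{-1}o$ is also a model for small $v(a)>0$. So $v(f(u))>0$ whenever $\langle\chi,\la\rangle\neq0$. Thus $\la$ fixes $\bar u$, and $\bar u=w$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}.1 and \ref{t:main}.2]
Part (1) follows from Proposition \ref{p:boxes}. For full $K$, part (2) follows from Propositions \ref{p:convex} and \ref{p:interior}. In general, choose a full extension $L$. Then $\cM(x)$ is a subset of the CAT(0) space $\cB_L$ that is closed under midpoints. Its closure in the completion of $\cB_L$ is therefore convex, and so it is a Hadamard space.
\end{proof}

\section{Completeness}\label{s:complete}
We first treat the building itself. The next statement is known \cite{BT72,MSSS13}. We give a proof because we need the failure of completeness to occur in every ball.

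\begin{prop}\label{p:complete}
Assume $K$ is complete and $H\ne1$. If $K$ is full, and $H$ is a torus or $K$ is spherically complete, then $\cB_K$ is complete. Otherwise, every ball of positive radius contains a Cauchy sequence with no limit in $\cB_K$.
\end{prop}

\begin{proof}
If $K$ is full and $H$ is a torus, then $\cB_K=N_\R$. Suppose $K$ is full and spherically complete. Then every norm on $V_K$ is diagonalizable and the space of all norms is complete \cite[\S1]{BE21}. So $\GL(V)(K)o=\cN_K$ is complete, and Lemma \ref{l:closed} shows that $\cB_K$ is complete.

For the converse, it suffices to find one Cauchy sequence with no limit. Indeed, $H(K)$ acts transitively, so it moves a tail of this sequence into any given ball.

Suppose $K$ is not full. Then $T(K)o\simeq N\otimes v(K^\times)$ is not complete, and it is closed in $\cB_K$ by Lemma \ref{l:closed}.

Suppose $K$ is full but not spherically complete, and $H$ is not a torus. Choose nested balls
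\[
D_n=\{z\in K\mid v(z-z_n)\ge\rho_n\}
\]
with empty intersection and with $\rho_n$ strictly increasing. As $K$ is complete, $\rho:=\lim\rho_n$ is finite. Let $\SL_2\to H$ be the homomorphism attached to a root $\alpha$. Choose $a_n$ with $v(a_n)=\rho_n/2$, and set
\[
g(z,a):=\begin{pmatrix}1&z\\0&1\end{pmatrix}\begin{pmatrix}a&0\\0&a^{-1}\end{pmatrix},
\qquad g_n:=g(z_n,a_n).
\]
For $m>n$ we have
\[
g_n^{-1}g_m=g\big((z_m-z_n)/a_n^2,\ a_m/a_n\big),
\]
and the first argument is integral. So $d(g_no,g_mo)=\frac12\|\alpha^\vee\|(\rho_m-\rho_n)$, and the sequence $g_no$ is Cauchy.

Suppose it converges. By Lemma \ref{l:closed} and the Iwasawa decomposition of $\SL_2(K)$, the limit has the form $g(z,a)o$. The non-zero entries of $g(z,a)^{-1}g_n$ are among
\[
a_n/a,\qquad a/a_n,\qquad (z_n-z)/(aa_n),
\]
and their valuations have non-negative lower limits. Hence $v(a)=\rho/2$ and $\liminf v(z_n-z)\ge\rho$. It follows that $z\in D_m$ for every $m$, a contradiction.
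\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}.3]
By Propositions \ref{p:convex} and \ref{p:interior}, $\cM(x)$ is closed in $\cB_K$ and contains a ball. Now apply Proposition \ref{p:complete} and Theorem \ref{t:main}.2.
\end{proof}

\section{The Berkovich space of models}\label{s:berk}
In this section we prove Theorem \ref{t:berk}. All valued fields are now complete. We choose the base point $o$ to be a polystable model over $K$.

\subsection{The quotient metric}
Let $L_1$ and $L_2$ be extensions of a complete valued field $F$. The Berkovich spectrum of $L_1\widehat\otimes_FL_2$ is non-empty and compact \cite{Ber90}. Its points correspond to the ways of embedding $L_1$ and $L_2$ in a common valued extension over $F$. We refer to the choice of such an extension as \emph{amalgamation}.

Let $p_1,p_2\in\Man(x)$ be represented by models $g_io$ over $L_i$. Define $\bar d(p_1,p_2)$ to be the infimum of $d(g_1o,g_2o)$ over all common extensions of $L_1$ and $L_2$ over $K$. By amalgamation, this is independent of the representatives.

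\begin{lem}\label{l:lift}
Let $\xi\in\cM(x_L)$ represent $p$, and let $q\in\Man(x)$. Over some extension of $L$, there is a model $\eta$ representing $q$ with $d(\xi,\eta)=\bar d(p,q)$.
\end{lem}

\begin{proof}
Order the numbers $e_j$ in \eqref{e:divisors} increasingly. Then $e_1+\dots+e_j$ is the least valuation of a $j\times j$ minor of $g_1^{-1}g_2$. So $d(g_1o,g_2o)$ is a continuous function on the spectrum of $L_1\widehat\otimes_KL_2$, and it attains its infimum.
\end{proof}

We call a pair $(\xi,\eta)$ as in the lemma \emph{optimal}. The lemma shows that $\bar d$ separates points, and applying it twice gives the triangle inequality. Thus $\bar d$ is the metric described in the introduction.

\begin{prop}\label{p:berkbasic}
The space $\Man(x)$ is complete, geodesic and contractible.
\end{prop}

\begin{proof}
Over a full field, the geodesic joining an optimal pair maps to a geodesic in $\Man(x)$.

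Next, let $(p_n)$ satisfy $\sum\bar d(p_n,p_{n+1})<\infty$. By Lemma \ref{l:lift}, it lifts to a sequence of models over a tower of fields, with consecutive pairs optimal. This sequence converges over a full spherically complete field containing the tower, by Theorem \ref{t:main}.3. Hence $\Man(x)$ is complete.

Finally, for $\theta\in[0,1]$, send a model $\xi$ over a full field to the point dividing the segment $[o,\xi]$ in ratio $\theta$. This commutes with field extension and is $1$-Lipschitz in $\xi$. So it descends to a contraction of $\Man(x)$.
\end{proof}

\subsection{Semisimple rank at most one}

\begin{prop}\label{p:rankone}
If $H$ has semisimple rank at most one, then $\Man(x)$ is CAT(0).
\end{prop}

\begin{proof}
By the Cartan decomposition,
\[
d(\xi,\eta)^2=\|\zeta(\xi)-\zeta(\eta)\|^2+\delta(\xi,\eta)^2.
\]
Here $\zeta(go)$ lies in the central part of $N_\R$ and records the valuations $v(\chi(g))$ of the characters $\chi$ of $H$. The function $\delta$ is a fixed multiple of the distance between the images in the tree of $\PGL_2$, and $\delta=0$ if $H$ is a torus. The Gromov product
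\[
(\xi|\eta):=\tfrac12\big(\delta(o,\xi)+\delta(o,\eta)-\delta(\xi,\eta)\big)
\]
satisfies $(\xi|\eta)\ge\min\{(\xi|\xi'),(\xi'|\eta)\}$ for every $\xi'$.

The quantities $\zeta(\xi)$ and $\delta(o,\xi)$ depend only on the class of $\xi$. So a pair representing $(p,q)$ is optimal exactly when its Gromov product takes the largest possible value, which we call $h(p,q)$. By Lemma \ref{l:lift}, the function $h$ satisfies the same inequality as the Gromov product.

Fix an optimal pair $(\xi_1,\xi_2)$ representing $(p_1,p_2)$, and let $m$ be the class of its midpoint. Take any $q\in\Man(x)$. By symmetry we may assume $h(q,p_1)\ge h(q,p_2)$. Choose $\eta$ representing $q$ so that $(\xi_1,\eta)$ is optimal. Since
\[
h(p_1,p_2)\ge\min\{h(p_1,q),h(q,p_2)\}=h(q,p_2),
\]
we get
\[
(\eta|\xi_2)\ge\min\{h(q,p_1),h(p_1,p_2)\}\ge h(q,p_2).
\]
Hence $(\xi_2,\eta)$ is optimal as well. The CAT(0) inequality in $\cB_L$ now gives
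\[
\bar d(q,m)^2\le\tfrac12\bar d(q,p_1)^2+\tfrac12\bar d(q,p_2)^2-\tfrac14\bar d(p_1,p_2)^2.
\]
A complete metric space in which each pair $(p_1,p_2)$ admits such a point $m$ is CAT(0) \cite{BH99,Bac14}.
\end{proof}

\subsection{Semisimple rank at least two}

\begin{prop}\label{p:ranktwo}
If $H$ has semisimple rank at least two, then some pair of points of $\Man(x)$ has two distinct midpoints.
\end{prop}

\begin{proof}
Let $\la_1,\la_2\in N$ be positive multiples of two distinct fundamental coweights. Set $P_i:=P_{\la_i}$ and $P:=P_1\cap P_2=P_{\la_1+\la_2}$. Both projections $H/P\to H/P_i$ have positive-dimensional fibers.

Call a scheme point $z\in H/P$ \emph{dominant} if it maps to the generic points of both $H/P_1$ and $H/P_2$. The generic point of $H/P$ is dominant. So is the generic point of a general hyperplane section, since such a section is irreducible and meets every fiber. Thus there are at least two dominant points.

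Fix $a\in K^\times$ with $v(a)>0$ small. For a dominant point $z$, choose $L$ and $h\in H(L^\circ)$ such that the reduction of $hP$ lies over $z$. Set
\[
\xi_i:=h\la_i(a^2)o\qquad\text{and}\qquad\mu_z:=h\la_1(a)\la_2(a)o.
\]
These are models by Proposition \ref{p:interior}, and $\mu_z$ is the midpoint of $\xi_1$ and $\xi_2$. We make three observations.

First, the class $p_i$ of $\xi_i$ is independent of $z$ and $h$. Indeed, the point $hP_i$ lies in the big cell of $H/P_i$, which is an affine space, and its coordinates have algebraically independent residues over $\kappa$. So they generate a copy of the rational function field over $K$ with the Gauss valuation. Given another choice $h'$, we amalgamate over the completion of this field. Then $h^{-1}h'\in P_i(L^\circ)$, and it fixes $\la_i(a^2)o$ by (i) in \S\ref{s:groups}.

Second, in any common extension, representatives of $p_1$ and $p_2$ lie in the $H(L^\circ)$-orbits of $\la_1(a^2)o$ and $\la_2(a^2)o$. Lemma \ref{l:chamber} gives
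\[
\bar d(p_1,p_2)=2v(a)\|\la_1-\la_2\|=d(\xi_1,\xi_2).
\]
Hence the class of $\mu_z$ is a midpoint of $p_1$ and $p_2$.

Third, suppose $\mu_z$ and $\mu_{z'}$ agree in a common extension. By (ii) in \S\ref{s:groups}, the reduction of $h^{-1}h'$ lies in $P$, and so $z=z'$. Distinct dominant points therefore give distinct midpoints.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:berk}]
Combine Propositions \ref{p:berkbasic}, \ref{p:rankone} and \ref{p:ranktwo}.
\end{proof}

\begin{rem}
The failure is not caused by automorphisms of $x$. Let $\cX$ be the stack of pairs of $3\times3$ matrices modulo $\PGL_3$, with the norm given by the Killing form. Take $x=(aM_1,aM_2)$, where $v(a)>0$ and the constant matrices $M_1,M_2$ generate the matrix algebra. Then $\Aut(x)$ is trivial, so $\Man(x)$ is also the fiber over $x$ of the map that \eqref{e:map} induces on underlying sets. Here $H=\PGL_3$, and this fiber is not CAT(0).
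\end{rem}

\section{Canonical models and applications}\label{s:canonical}

\subsection{Boundedness}

\begin{prop}\label{p:bounded}
The space $\cM(x)$ is bounded if and only if $x$ is stable.
\end{prop}

\begin{proof}
The point $x$ is stable exactly when the orbit $Hu$ is closed in $U_K$ and $u$ has finite stabilizer. In this case the map $H_K\to U_K$ sending $g$ to $g^{-1}u$ is finite. So the matrix entries of $g^{\pm1}$ on $V$ satisfy monic equations with coefficients in $A\otimes K$. These coefficients are bounded on $U(K^\circ)$. Hence the entries are bounded on $\cM(x)$, and so is $d$.

If $x$ is not stable, the Hilbert--Mumford criterion gives a non-trivial cocharacter $\la$ of $H_K$ such that $\lim_{t\to0}\la(t)^{-1}u$ exists in $U_K$. The limit still exists after conjugating $\la$ by an element of its parabolic subgroup. By the Iwasawa decomposition, we may therefore assume that $\la$ is $H(K^\circ)$-conjugate to an element of $N$. After translating $u$, we may assume $\la\in N$.

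Then $f(u)=0$ for each $f\in W$ of weight $\chi$ with $\langle\chi,\la\rangle<0$. By \eqref{e:affine}, $\la(a)o$ is a model whenever $v(a)\ge0$. So $\cM(x)$ is unbounded.
\end{proof}

\subsection{Concavity of the depth}

\begin{prop}\label{p:depth}
If $K$ is full and $\cM(x)\ne\cB_K$, then the depth is a concave function on $\cM(x)$.
\end{prop}

\begin{proof}
By Proposition \ref{p:interior}, the non-polystable models form the boundary of $\cM(x)$ in the geodesic space $\cB_K$. So $\depth(\xi)$ is the distance from $\xi$ to $\cB_K\setminus\cM(x)$.

Let $E\subset A$ be a non-trivial irreducible $H$-submodule over $\kappa$, with highest weight $\chi_E$. Set
\[
\phi_E(go):=\min_{f\in E}v\big(f(g^{-1}u)\big)\in\R\cup\{\infty\}.
\]
On each flat $gT(K)o$, this is a minimum of affine functions whose linear parts are weights of $E$, unless it is identically $\infty$. So $\phi_E$ is concave, and it is $\|\chi_E\|$-Lipschitz when finite. It suffices to show that
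\[
\depth(\xi)=\inf_E\frac{\phi_E(\xi)}{\|\chi_E\|}.
\]

The algebra $A$ is spanned by $A^H$ and the submodules $E$. So $\cM(x)$ is the set where all $\phi_E$ are non-negative, and the Lipschitz bound gives the inequality ``$\ge$''.

For the reverse inequality, move $\xi$ to $o$ and fix $E$ with $\phi_E$ finite. The $H(\kappa)$-translates of a highest weight vector $f$ span $E$. After translating $u$, we may thus assume $v(f(u))=\phi_E(o)$. Take $\tau\in T(K)$ with $\|v(\tau)\|=r$ and $\langle\chi_E,v(\tau)\rangle=-r\|\chi_E\|$. By \eqref{e:affine}, $\tau o$ is not a model when $r>\phi_E(o)/\|\chi_E\|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:canonical}]
The first claim is Proposition \ref{p:bounded}. If $H=1$, then $x$ has a single model, and it is polystable. So assume $H\neq1$ and $x$ is stable.

Then $\cM(x)$ is a bounded Hadamard space, and it differs from $\cB_K$. The depth is bounded, continuous and concave. Its non-empty superlevel sets are nested, bounded, closed and convex, so they have a common point \cite{Bac14}. Thus the models of maximal depth form a non-empty closed convex set $C$.

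The maximal depth is positive by Proposition \ref{p:interior}, so every model in $C$ is polystable. The circumcenter of $C$ is unique and lies in $C$. An isometry preserving polystability preserves $C$, and hence fixes its circumcenter.
\end{proof}

\subsection{Discrete valuation rings}
Let $R$ be a henselian DVR of residue characteristic zero, with fraction field $F$. Suppose that $\cX$, its good moduli space and the norm are defined over $R$, and take $K=\overline F$. A \emph{root model} of $x\in\cX(F)$ is an extension of $x$ to a root stack $\sqrt[n]{\Spec R}$ along the closed point. We identify a root model with its pullbacks to higher root stacks. Their existence is studied in \cite{BIS25}.

\begin{cor}\label{c:dvr}
If $x$ has a root model, then the root models of $x$ form a metric space whose completion is a Hadamard space.
\end{cor}

\begin{proof}
The group $\operatorname{Gal}(K/F)$ carries boxes to boxes of the same length. So it acts on $\cM(x_K)$ by isometries. By uniqueness of midpoints, its fixed set is closed under midpoints, and so it has a Hadamard completion. It remains to identify this set with the set of root models.

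A root model clearly gives a fixed point. Conversely, a fixed model is defined over the valuation ring $R'$ of a finite Galois extension $F'/F$. The descent datum of $x_{F'}$ extends over $K^\circ$, and hence over $R'$, because the diagonal of $\cX$ is affine. So the model descends uniquely to $[\Spec R'/\operatorname{Gal}(F'/F)]$. This is a root stack of $\Spec R$, since $F'/F$ is tame.
\end{proof}

\subsection{Fano varieties}
The stack of K-semistable $\Q$-Fano varieties of fixed dimension and volume is of finite type, has affine diagonal, and admits a separated good moduli space \cite{Xu25}. The square of the $L^2$ norm of a torus action is a rational quadratic form. It is locally constant in families and positive on non-trivial $\G_m$-actions \cite[Lemmas 2.4, 3.2 and 3.3]{BHLLX21}. So it is a norm on graded points. The closed points of the stack are the K-polystable varieties, and the stable points are the K-stable ones. Theorems \ref{t:main}, \ref{t:berk} and \ref{t:canonical} give the following.

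\begin{cor}\label{c:fano}
Assume $K$ is full and spherically complete. Let $Y$ be a $\Q$-Fano variety over $K$ with a K-semistable model, and let $Y_0$ be its K-polystable limit.
\begin{enumerate}
\item The K-semistable models of $Y$, with the $L^2$ metric, form a Hadamard space. It is bounded if and only if $Y$ is K-stable.
\item If $Y$ is K-stable, then it has a canonical model with special fiber $Y_0$.
\item The Berkovich space of K-semistable models of $Y$ is CAT(0) if and only if $\Aut(Y_0)$ has semisimple rank at most one.
\end{enumerate}
\end{cor}

\end{document}
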